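\documentclass[leqno,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\def\r{{\mathbb R}}
\def\P{{\bf P}}
\def\E{{\bf E}}
\def\Q{{\bf Q}}
\def\bP{\overline{\bf P}}
\def\bE{\overline{\bf E}}
\def\1{{\bf 1}}
\def\e{{\bf e}}
\def\Var{{\rm Var}}
\def\Cov{{\rm Cov}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Remark}[theorem]{Remark}
\newtheorem*{assa}{Assumption (A)}

\title{Finite size corrections to the overlap in the glassy phase\\ of log-correlated Gaussian potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the overlap of two points sampled from the Gibbs measure of a log-correlated Gaussian potential, at and below the freezing temperature. When the cut-off $e^{-t}$ is removed, the overlap takes no value strictly between $0$ and $1$. We compute the first correction to its law, which has order $t^{-1/2}$ and is universal. This proves a prediction of Derrida and Mottishaw for Gaussian disorder. The result holds for star scale invariant fields in every dimension, the planar discrete free field, the directed polymer on a tree and branching Brownian motion. We also find the correction for any number of sampled points.
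\end{abstract}

{\footnotesize\noindent{\bf Key words or phrases:} overlap, freezing, replica symmetry breaking, Ghirlanda--Guerra identities, Gaussian free field, branching Brownian motion.}

\tableofcontents

\section{Introduction}

Let $H$ be a centered Gaussian potential on $[0,1]^d$ with covariance $D(x,y)+O(1)$, where $D(x,y)=t\wedge\ln_+\frac1{|x-y|}$ and $t$ is large. Draw two independent points $x_1,x_2$ from the Gibbs measure $\mu(dx)\propto e^{\gamma H(x)}dx$. The ratio $q=D(x_1,x_2)/t$ is their overlap. For $\gamma>\gamma_c=\sqrt{2d}$, the freezing theorem of Madaule, Rhodes and Vargas \cite{MRV} shows that $\mu$ becomes purely atomic. The overlap tends to $0$ with probability $\gamma_c/\gamma$ and to $1$ otherwise. We determine how often it takes an intermediate value: for $0<a<a'<1$, after averaging over $H$,
\begin{equation}\label{DM}
{\rm Prob}(a<q\le a')\sim\frac1{\gamma\sqrt{2\pi t}}\int_a^{a'}\frac{du}{u^{3/2}(1-u)^{3/2}}\qquad(t\to\infty).
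\end{equation}
At $\gamma=\gamma_c$ the same formula holds with $(1-u)^{1/2}$ in place of $(1-u)^{3/2}$.

The question comes from physics. The two-valued limit is known as one step replica symmetry breaking. It was found by Derrida and Spohn \cite{DS} for polymers on trees, and by Carpentier and Le Doussal \cite{CD} for log-correlated potentials. In 2016, Derrida and Mottishaw \cite{DM} predicted the correction \eqref{DM} for trees and for branching Brownian motion, by a non rigorous analysis of travelling waves. Cao, Le Doussal, Rosso and Santachiara \cite{Cao1,Cao2} then related such corrections to Liouville field theory and to the planar free field.

On the mathematical side, the limit itself is well understood. We refer to \cite{BK,Jag,Mal} for trees, to \cite{AZ1,AZ2,BL,GN} for Euclidean fields, to \cite{BH} for the freezing theorem with general mollifiers, and to \cite{Oui} for a random model of the zeta function. For the corrections, the closest work is that of Chataignier and Pain \cite{CP}. They treat branching Brownian motion at high temperature, where positive overlaps are exponentially rare. To our knowledge, \eqref{DM} has not been proved in any of these models.

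Our proof rests on the picture behind \cite{MRV}. There the field is decomposed along the path $s\mapsto X_s(x)$ formed by its successive approximations at one point. The paths that matter stay far below the line $\gamma_cs$ at intermediate scales, so the Gibbs weight of $x$ depends only on the two ends of the path. We turn this into an estimate in total variation, using the freezing theorem to bound the partition function from below. The contribution of the two ends never has to be computed, because $\mu$ is a probability measure. It follows that $\gamma_cs-X_s(x)$ is close to a Brownian excursion. For branching random walks this limit is due to Chen, Madaule and Mallein \cite{CMM}. The meander which replaces it at $\gamma_c$ is due to Madaule \cite{Mad}; see also \cite{Pain}.

The second ingredient is Gaussian integration by parts, as used in \cite{GG,BK,AZ1,Jag} to obtain the limit. We apply it one order further. It identifies the distribution function of the overlap with the mean slope of the path, divided by $\gamma$. A distribution function is monotone, so the asymptotics of the mean path can be differentiated. Thus the density in \eqref{DM} is, up to the factor $-1/(\gamma\sqrt t)$, the second derivative of the mean of a Brownian excursion.

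\section{Setup and main results}

\subsection{The models}\label{models}

Each model consists of a finite measure space $(E,m)$, a function $D:E\times E\to[0,t]$, a potential $H$ on $E$, and a parameter $d$. We put $\gamma_c=\sqrt{2d}$.

\medskip\noindent{\bf Star scale invariant fields.} Let $k$ be a continuous, nonnegative, compactly supported covariance kernel on $\r^d$ with $k(0)=1$ and $|k(x)-1|\le C|x|$. Let $(X_s(x))$ be the centered Gaussian process with
\[
\E[X_s(x)X_r(y)]=K_{s\wedge r}(x-y),\qquad K_s(x)=\int_0^sk(e^ux)\,du .
\]
We take $E=[0,1]^d$, $m=e^{dt}dx$, $H=X_t$ and $D(x,y)=t\wedge\ln_+\frac1{|x-y|}$.

\medskip\noindent{\bf Discrete Gaussian free field.} Here $d=2$ and $H$ is the free field on $V_N=\{1,\dots,N-1\}^2$ with zero boundary values. It is normalized so that its covariance is $\ln\frac N{|x-y|\vee1}+O(1)$ in the bulk. Fix $\delta\in(0,\frac12)$. We take $E=V_N\cap[\delta N,(1-\delta)N]^2$ with the counting measure, $t=\min_E\Var\,H=\ln N+O(1)$ and $D(x,y)=t\wedge\ln_+\frac N{|x-y|}$.

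\medskip\noindent{\bf Directed polymer on a tree.} Here $d=1$ and $E$ is the set of leaves of the $b$-ary tree of depth $N$, with the counting measure. The edges carry independent centered Gaussian weights of variance $\ln b$, and $H(x)$ is their sum from the root to $x$. We take $t=N\ln b$, and $D(x,y)$ is $\ln b$ times the number of edges shared by the two paths.

\medskip\noindent{\bf Branching Brownian motion.} Particles move as standard Brownian motions and split in two at rate $1$. Here $d=1$ and $E$ is the set of particles alive at time $t$, with the counting measure. The position of $x$ is $H(x)$, and $D(x,y)$ is the time at which the ancestries of $x$ and $y$ separate.

\subsection{Results on the overlap}

Fix $\gamma\ge\gamma_c$ and let $\mu$ be the probability measure on $E$ proportional to $e^{\gamma H}m$. We write $\langle\cdot\rangle$ for the average over independent samples $x_1,x_2,\dots$ from $\mu$, and $D_{ij}=D(x_i,x_j)$. For $a\in(0,1)$ define
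\begin{equation}\label{alphat}
\alpha_t(a)=\begin{cases}
\displaystyle\frac{\gamma_c}\gamma+\frac1\gamma\sqrt{\frac2{\pi t}}\,\frac{2a-1}{\sqrt{a(1-a)}}&\text{if }\gamma>\gamma_c,\\[3mm]
\displaystyle 1-\frac1{\gamma_c}\sqrt{\frac2{\pi t}}\,\sqrt{\frac{1-a}a}&\text{if }\gamma=\gamma_c.
\end{cases}
\end{equation}
In the three statements below, $c>0$ depends only on the model and on $\gamma$. The errors are uniform for $a$ in compact subsets of $(0,1)$.

\begin{theorem}\label{main}{\bf (Law of the overlap)} In each of the four models, as $t\to\infty$,
\[
\E\langle\1_{\{D_{12}\le at\}}\rangle=\alpha_t(a)+O(t^{-1/2-c}).
\]
\end{theorem}

Since $\frac{d}{da}\frac{2a-1}{\sqrt{a(1-a)}}=\frac12(a(1-a))^{-3/2}$, this gives \eqref{DM}. The critical formula follows in the same way. The Ghirlanda--Guerra identities also hold to this precision.

\begin{theorem}\label{GGthm}{\bf (Several replicas)} Let $n\ge1$. Uniformly over measurable functions $F=F(x_1,\dots,x_n)$ with $|F|\le1$,
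\[
n\,\E\langle F\,\1_{\{D_{1,n+1}>at\}}\rangle=\E\Big\langle F\Big(1-\alpha_t(a)+\sum_{j=2}^n\1_{\{D_{1j}>at\}}\Big)\Big\rangle+O(t^{-1/2-c}).
\]
\end{theorem}

\begin{corollary}\label{PD}
Let $\Pi$ be a partition of $\{1,\dots,n\}$ with blocks of sizes $n_1,\dots,n_p$. Let $F_\Pi$ be the indicator of the event that $D_{ij}>at$ exactly when $i$ and $j$ are in the same block. Then, with $\theta=\alpha_t(a)$,
\[
\E\langle F_\Pi\rangle=\frac{(p-1)!\,\theta^{p-1}}{(n-1)!}\prod_{i=1}^p\prod_{j=1}^{n_i-1}(j-\theta)+O(t^{-1/2-c}).
\]
\end{corollary}

This is the sampling formula of the Poisson--Dirichlet law with parameters $(\theta,0)$. So the correction of order $t^{-1/2}$ preserves the Poisson--Dirichlet form and makes its parameter depend on the depth.

\begin{Remark}
We treat Gaussian disorder only, whereas the prediction of \cite{DM} also concerns other weights on trees. We obtain the distribution function of the overlap, and not a local limit theorem for a single value of $D_{12}$.
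\end{Remark}

\subsection{A general framework}

We prove these results for any family of models, indexed by $t$, that satisfies the assumption below. The data $(E,m,D)$ may depend on a random environment, such as the genealogy of branching Brownian motion. Gaussian laws and covariances are then understood conditionally on the environment, and $F$ may depend on it. All fields are jointly measurable.

A quantity is called {\it negligible} if it is $O(t^{-A})$ for every $A$. We set
\[
\ell=\ln t,\qquad\alpha=\frac{\gamma_c}\gamma,\qquad U(x)=\gamma_ct-H(x),\qquad Z=\int_Ee^{-\gamma U}dm,
\]
and we put $\kappa=3/2$ if $\gamma>\gamma_c$ and $\kappa=1/2$ if $\gamma=\gamma_c$.

\begin{assa} There are constants $C_0,c_0>0$ such that the following holds for all large $t$.
\begin{description}
\item[A1.] The function $D$ is symmetric, $D(x,x)=t$, and $D(x,z)\ge D(x,y)\wedge D(y,z)-C_0$. To each $x$ is attached a standard Brownian motion $(X_s(x))_{s\le t}$. These motions and $H$ are jointly centered Gaussian, and
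\begin{gather*}
|\Cov(H(x),H(y))-D(x,y)|\le C_0,\\
\Var(X_s(x)-X_s(y))\le C_0\big(1+(s-D(x,y))_+\big),\\
\Cov(X_s(x),H(y))=\int_0^sQ_r(x,y)\,dr,
\end{gather*}
where $Q_r(x,x)=1$ and $|Q_r(x,y)-\1_{\{r\le D(x,y)\}}|\le C_0e^{-c_0|r-D(x,y)|}$.
\item[A2.] Outside a set of environments of negligible probability, $m(E)\le C_0\ell^2e^{dt}$ and the following holds for all $s\in[0,t]$. For every $x$, $m\{y:D(x,y)\ge s\}\le t^{C_0}e^{d(t-s)}$. The space $E$ has a partition into at most $t^{C_0}e^{ds}$ cells, within each of which $D\ge s-C_0$. For $s=t$ the cells have mass between $1/C_0$ and $C_0$.
\item[A3.] For $0\le y\le\ell^2$, $\ \P(Z^\alpha\le t^{-\kappa}e^{-y})\le C_0e^{-c_0y}$.
\end{description}
\end{assa}

\begin{Proposition}\label{examples}
The four models satisfy Assumption (A) for every $\gamma\ge\gamma_c$.
\end{Proposition}

Put
\[
B_s(x)=\gamma_cs-X_s(x),\qquad\widehat B(x)=\big(t^{-1/2}B_{at}(x)\big)_{a\in[0,1]}.
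\]
Let $\e$ be a normalized Brownian excursion if $\gamma>\gamma_c$, and a Brownian meander of length $1$ if $\gamma=\gamma_c$. Let $\mathcal L$ be the set of $1$-Lipschitz maps from $C([0,1])$, with the uniform norm, to $[-1,1]$.

\begin{theorem}\label{path}{\bf (Path of a sampled point)} Under Assumption (A), there is $c>0$ such that for every $n\ge1$, uniformly over $|F|\le1$ and $f\in\mathcal L$,
\[
\E\langle F(x_1,\dots,x_n)\,f(\widehat B(x_1))\rangle=\E\langle F\rangle\,\E f(\e)+O(t^{-c}).
\]
\end{theorem}

\section{Proofs of the results on the overlap}

In this section we deduce Theorems \ref{main} and \ref{GGthm} from Theorem \ref{path} and Proposition \ref{apriori}, which are proved afterwards. Assumption (A) is in force until Section \ref{sec:models}.

\subsection{Notations}

The constants $C,c>0$ may change from line to line. They depend on $\gamma,d,C_0,c_0$, and $C$ may also depend on $n$ and on the range of $a$. All our theorems concern expectations of bounded quantities. We may therefore condition on the good environments of A2, which preserves A3 up to constants. From now on A2 holds surely.

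Let $g(x)=e^{-\gamma U(x)}/Z$ be the density of $\mu$. We use two measures on pairs formed by a realization $\omega$ of the model and a point $x\in E$:
\[
\bP=g(x)\,\P(d\omega)\,m(dx),\qquad\Q=e^{-\gamma_cU(x)}\,\P(d\omega)\,m(dx).
\]
The first is the joint law of the model and of one sample, and we write $\bE$ for its expectation. When working under these measures we write $B_s$ for $B_s(x)$.

By A1, the variable $R(x)=H(x)-X_t(x)$ is independent of $X_\cdot(x)$ and has variance at most $C_0$. Since $\gamma_c^2=2d$, we have $\E e^{-\gamma_cU(x)}\le Ce^{-dt}$. Hence $\Q$ has total mass at most $C\ell^2$. By the Cameron--Martin formula, under $\Q$ and given $x$ and the environment, $B$ is a standard Brownian motion, and $R(x)$ is Gaussian with bounded mean and variance.

We record two more consequences of A1. First,
\begin{equation}\label{cov}
\Cov(X_s(x),H(y))=s\wedge D(x,y)+O(1).
\end{equation}
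Second, if $x$ and $x'$ lie in the same cell of level $s$, then
\begin{equation}\label{cell}
|s\wedge D(x,y)-s\wedge D(x',y)|\le C\quad\text{for all }y.
\end{equation}

\subsection{Two Gaussian identities}

\begin{Lemma}\label{shift}
Let $\xi$ be a centered field on $E$, jointly Gaussian with $H$. Assume that $\Var\,\xi(x)\le\sigma^2$ and $|\Cov(\xi(x),H(y))|\le\rho$ for all $x,y$. Then
\[
\bE\,e^{\lambda\xi(x)}\le e^{\lambda^2\sigma^2/2+2\gamma\rho|\lambda|},\qquad\lambda\in\r.
\]
In particular, if $\sigma,\rho\le C$, then $\bP(|\xi(x)|>u)\le Ce^{-cu^2}$.
\end{Lemma}

\noindent{\it Proof.} Fix $x$. Weighting $\P$ by $e^{\lambda\xi(x)}$ contributes a factor at most $e^{\lambda^2\sigma^2/2}$ and shifts $H$ by a function bounded by $\rho|\lambda|$. Such a shift multiplies $g(x)$ by at most $e^{2\gamma\rho|\lambda|}$. It remains to integrate over $x$ and use $\int g\,dm=1$.\qed

\medskip
For $F=F(x_1,\dots,x_n)$ and $0\le r<t$, set
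\[
\Gamma_F(r)=\E\Big\langle F\Big(\sum_{j=1}^n\1_{\{D_{1j}>r\}}-n\1_{\{D_{1,n+1}>r\}}\Big)\Big\rangle .
\]

\begin{Lemma}\label{ibp}
Uniformly over $|F|\le1$ and $s\le t$,
\[
\E\langle F\,X_s(x_1)\rangle=\gamma\int_0^s\Gamma_F(r)\,dr+O(1).
\]
\end{Lemma}

\noindent{\it Proof.} Fix $x_1,\dots,x_n$ and put $\psi(y)=\Cov(X_s(x_1),H(y))$. The expectation of $e^{\lambda X_s(x_1)-\lambda^2s/2}\prod_jg(x_j)$ equals that of $\prod_jg(x_j)$ with $H$ replaced by $H+\lambda\psi$. As $\psi$ is bounded, we may differentiate at $\lambda=0$. This gives
\[
\E\Big[X_s(x_1)\prod_jg(x_j)\Big]=\gamma\,\E\Big[\Big(\sum_j\psi(x_j)-n\int\psi\,d\mu\Big)\prod_jg(x_j)\Big].
\]
Integrate against $F\,dm^{\otimes n}$, then use \eqref{cov} and $s\wedge D=\int_0^s\1_{\{D>r\}}dr$.\qed

\subsection{Proof of Theorems \ref{main} and \ref{GGthm}}

Let $\varphi(a)=\E\,\e_a$. By Lemma \ref{means}, $\varphi$ is smooth on $(0,1)$ and
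\begin{equation}\label{alphaphi}
\alpha_t(a)=\alpha-\frac{\varphi'(a)}{\gamma\sqrt t}.
\end{equation}

We first compute the mean path. Lemma \ref{shift} with $\xi=X_s$ and $\lambda=\pm1/t$ gives $\bE B_s^2\le Ct^2$. By Proposition \ref{apriori}(b), the event $\{|B_s|>\ell^3\sqrt t\}$ has negligible $\bP$-probability. By the Cauchy--Schwarz inequality, its contribution to $\bE|B_s|$ is negligible too. Now apply Theorem \ref{path} to $f(w)=(-1)\vee(\ell^{-3}w_a)\wedge1$. After decreasing $c$ we obtain, uniformly in $a\in[0,1]$ and $|F|\le1$,
\[
\E\langle F\,B_{at}(x_1)\rangle=\sqrt t\,\varphi(a)\,\E\langle F\rangle+O(t^{1/2-c}).
\]
We may assume $c<1/2$. With Lemma \ref{ibp}, this gives
\[
\int_0^s\Gamma_F(r)\,dr=\Big(\alpha s-\frac{\sqrt t}\gamma\,\varphi(s/t)\Big)\E\langle F\rangle+O(t^{1/2-c}).
\]
Let $s=at$ and $h=t^{1-c/2}$. Take the difference of this relation at $s+h$ and at $s$. By Taylor's formula and \eqref{alphaphi},
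\begin{equation}\label{avg}
\frac1h\int_s^{s+h}\Gamma_F(r)\,dr=\alpha_t(a)\,\E\langle F\rangle+O(t^{-1/2-c/2}).
\end{equation}
The same holds for the average over $[s-h,s]$.

For $n=1$ and $F=1$, the function $\Gamma_F(r)=\E\langle\1_{\{D_{12}\le r\}}\rangle$ is nondecreasing. Its value at $s$ thus lies between the two averages. This proves Theorem \ref{main}.

Theorem \ref{main} in turn gives
\begin{equation}\label{window}
\E\langle\1_{\{|D_{12}-s|\le h\}}\rangle=O(t^{-1/2-c/2}).
\end{equation}
For general $F$ and $r\in[s,s+h]$, the difference $|\Gamma_F(r)-\Gamma_F(s)|$ is at most $2n$ times the left-hand side of \eqref{window}. Hence \eqref{avg} yields $\Gamma_F(s)=\alpha_t(a)\E\langle F\rangle+O(t^{-1/2-c/2})$. This is Theorem \ref{GGthm}.\qed

\subsection{Proof of Corollary \ref{PD}}

By A1, the relation $D_{ij}>at$ is transitive on $\{1,\dots,n+1\}$ unless some $D_{ij}$ lies in $[at-C_0,at]$. By \eqref{window}, we may ignore this event. Apply Theorem \ref{GGthm} to $F_\Pi$, with a member of the $i$-th block in the role of $x_1$. Up to the stated error, the probability that $\Pi$ occurs and that $n+1$ joins this block is $\frac{n_i-\theta}n\E\langle F_\Pi\rangle$. The probability that $\Pi$ occurs and that $n+1$ opens a new block is then $\frac{p\theta}n\E\langle F_\Pi\rangle$. The formula follows by induction on $n$.\qed

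\section{Estimates on the path of a sampled point}

We fix $\epsilon=1/20$ and $L=\sqrt t$. We shall use two intervals of scales $J\subset I$:
\[
\begin{array}{lll}
I=[L,t-L],&J=[2L,t-2L]&\text{if }\gamma>\gamma_c,\\[1mm]
I=[L,t],&J=[2L,t]&\text{if }\gamma=\gamma_c.
\end{array}
\]
Define the event that the path is high on $I$, the points which separate from $x$ during $I$, and their contribution to $Z$:
\[
\mathcal H=\{\min_IB\ge\ell^2\},\qquad S=\{y:D(x,y)\in I\},\qquad Z_S=\int_Se^{-\gamma U}dm .
\]

\begin{Proposition}\label{apriori}
Let $\mathcal T$ be the event on which:
\begin{itemize}
\item[(a)] $g(x)\le t^\epsilon$ and $Z^\alpha\ge e^{-\ell^2}$;
\item[(b)] $|R(x)|\le\ell^2$, and $|B_s-B_r|\le\ell^2\sqrt{1+|s-r|}$ for all $r,s\in[0,t]$;
\item[(c)] $B_s\ge-3\ell^2$ for all $s\in[0,t]$;
\item[(d)] $B_t\le2\ell^3$, in the case $\gamma>\gamma_c$.
\end{itemize}
Then $\bP(\mathcal T^c)$ is negligible.
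\end{Proposition}

\begin{Proposition}\label{repulsion}
Let $\mathcal T'=\mathcal T\cap\{Z^\alpha\ge t^{-\kappa-\epsilon}\}$. On $\mathcal T'$ we have $d\bP/d\Q\le t^{\kappa+2\epsilon}$. Moreover $\bP(\mathcal T'\cap\mathcal H)\ge1-Ct^{-c}$.
\end{Proposition}

\begin{Proposition}\label{shell}
We have $\int_{\mathcal H}Z_S^\alpha\,d\Q\le t^Ce^{-\gamma_c\ell^2}$.
\end{Proposition}

\subsection{Proof of Proposition \ref{apriori}}

(a) The bound on $Z$ follows from A3. Let $\xi(x)$ be $H(x)$ minus the $m$-average of $H$ over the cell of level $t$ containing $x$. Restricting $Z$ to this cell and using Jensen's inequality, we get $g(x)\le C_0e^{\gamma\xi(x)}$. By A1 and \eqref{cell}, Lemma \ref{shift} applies to $\xi$ with $\sigma,\rho\le C$. Thus $\bP(g(x)>t^\epsilon)\le Ce^{-c\ell^2}$.

When $g(x)\le t^\epsilon$ we have $g(x)\le t^\epsilon g(x)^\alpha$, which reads
\begin{equation}\label{dom}
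\frac{d\bP}{d\Q}\le t^\epsilon Z^{-\alpha}.
\end{equation}

(b) By Gaussian tail bounds, (b) fails on a set of $\Q$-measure at most $t^Ce^{-c\ell^4}$. On (a), the density in \eqref{dom} is at most $e^{2\ell^2}$. So (b) fails with negligible $\bP$-probability.

(c) Let $s\le t$ be an integer. Choose a point in each cell of level $s$, and let $x^*$ be the point chosen in the cell of $x$. By A2 and a union bound,
\[
\P\Big(\max_{x^*}X_s(x^*)>\gamma_cs+\tfrac12\ell^2\Big)\le t^{C_0}e^{ds}e^{-ds-\gamma_c\ell^2/2}.
\]
By A1, \eqref{cov} and \eqref{cell}, Lemma \ref{shift} applies to $X_s(x)-X_s(x^*)$ with $\sigma,\rho\le C$. So this difference exceeds $\ell^2/2$ with negligible $\bP$-probability. Hence, outside a negligible set, $B_s\ge-\ell^2$ at all integer times. Together with (b), this gives (c).

(d) On (a) and $\{U(x)>\ell^3\}$,
\[
\frac{d\bP}{d\Q}=\frac{e^{-(\gamma-\gamma_c)U(x)}}Z\le e^{\ell^2/\alpha-(\gamma-\gamma_c)\ell^3}.
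\]
This event is therefore negligible. We conclude with (b) and $B_t=U(x)+R(x)$.\qed

\subsection{Proof of Proposition \ref{repulsion}}

The first claim is \eqref{dom}. By A3 and Proposition \ref{apriori}, $\bP(\mathcal T')\ge1-Ct^{-c}$. It remains to bound $\Q(\mathcal T\setminus\mathcal H)$.

Let $v=2\ell^3$. On $\mathcal T\setminus\mathcal H$, the process $B+v$ is positive on $[0,t]$ by (c). By (b), it is at most $2v$ at some integer time $j\in[L-1,\max I]$. Let $p_s(z,z')$ be the transition density of Brownian motion killed at $0$. We use the Markov property at time $j$ and the bounds \eqref{killed}.

If $\gamma>\gamma_c$, we also have $B_t+v\le2v$ by (d). For a standard Brownian motion these constraints have probability at most
\[
\sum_j\int_0^{2v}\!\!\int_0^{2v}p_j(v,z)\,p_{t-j}(z,z')\,dz\,dz'\le Cv^6\sum_j\frac1{j^{3/2}(t-j)^{3/2}}\le\frac{Cv^6}{t^{3/2}\sqrt L}.
\]
If $\gamma=\gamma_c$, the probability is at most
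\[
\sum_j\int_0^{2v}p_j(v,z)\,\frac{Cv}{\sqrt{1+t-j}}\,dz\le Cv^4\sum_j\frac1{j^{3/2}\sqrt{1+t-j}}\le\frac{Cv^4}{\sqrt t\sqrt L}.
\]
The mass of $\Q$ is at most $C\ell^2$. In both cases we get $\Q(\mathcal T\setminus\mathcal H)\le C\ell^{20}t^{-\kappa-1/4}$, and so $\bP(\mathcal T'\setminus\mathcal H)\le C\ell^{20}t^{2\epsilon-1/4}$.\qed

\subsection{Proof of Proposition \ref{shell}}

Fix the environment and $x$. Since $\alpha\le1$, $Z_S^\alpha$ is at most the sum of $(\int_Ae^{-\gamma U}dm)^\alpha$ over the cells $A$ of level $t$ that meet $S$. In such a cell choose $z\in A\cap S$, and put $s=D(x,z)$ and $\xi(y)=H(y)-H(z)$. As $s\in I$, we have $\1_{\mathcal H}\le e^{\gamma_c(B_s-\ell^2)}$. Therefore
\[
\E\Big[e^{-\gamma_cU(x)}\1_{\mathcal H}\Big(\int_Ae^{-\gamma U}dm\Big)^\alpha\Big]\le e^{-\gamma_c\ell^2-2d(2t-s)}\,\E\Big[e^{\gamma_c\Psi}\Big(\int_Ae^{\gamma\xi}dm\Big)^\alpha\Big],
\]
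where $\Psi=H(x)+H(z)-X_s(x)$.

By A1 and \eqref{cov}, $\Var\,\Psi=2t-s+O(1)$. Hence $\E e^{\gamma_c\Psi}\le Ce^{d(2t-s)}$. For $y\in A$, both $\Var\,\xi(y)$ and $\Cov(\xi(y),\Psi)$ are bounded, by A1, \eqref{cov} and \eqref{cell}. Apply Jensen's inequality under the probability proportional to $e^{\gamma_c\Psi}\P$, and recall that $m(A)\le C_0$. The right-hand side above is then at most $Ce^{-\gamma_c\ell^2-d(2t-s)}$.

A cell with $s\in[j,j+1)$ is contained in $\{y:D(x,y)\ge j-2C_0\}$ and has mass at least $1/C_0$. By A2 there are at most $t^Ce^{d(t-j)}$ such cells. Summing over the cells and over $j$ gives $t^Ce^{-\gamma_c\ell^2-dt}$. Integrating over $x$ ends the proof.\qed

\section{Proof of Theorem \ref{path}}

We shall replace $Z$ by a quantity that does not depend on the shape of the path during $J$.

\subsection{A decomposition of the potential}

Fix the environment and $x$, and write $X_s=X_s(x)$ and $T=|J|$. For $s\in J$, set
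\[
\beta_s=\begin{cases}
X_s-X_{2L}-\frac{s-2L}T\,(X_{t-2L}-X_{2L})&\text{if }\gamma>\gamma_c,\\
X_s-X_{2L}&\text{if }\gamma=\gamma_c.
\end{cases}
\]
The orthogonal projection of $H(y)$ on the Gaussian space spanned by $\beta$ is
\[
\Delta(y)=\int_JQ_r(x,y)\,d\beta_r .
\]
Put $U^\circ(y)=U(y)+\Delta(y)$. Let $\mathcal A$ be the $\sigma$-field generated by the environment, the point $x$, the field $U^\circ$, the variable $R(x)$, and the path on $[0,2L]$. If $\gamma>\gamma_c$, we include also the path on $[t-2L,t]$. By orthogonality, $\beta$ is independent of $\mathcal A$ under $\P$.

If $\gamma>\gamma_c$, then $U(x)=B_t-R(x)$ is $\mathcal A$-measurable. If $\gamma=\gamma_c$, then $e^{-\gamma_cU(x)}$ is $e^{\gamma_c\beta_t}$ times an $\mathcal A$-measurable factor. This gives the following description.

\medskip\noindent$(*)$ {\it Under $\Q$ and given $\mathcal A$, the process $(B_s)_{s\in J}$ is a Brownian bridge between its endpoints if $\gamma>\gamma_c$. It is a Brownian motion started from $B_{2L}$ if $\gamma=\gamma_c$.}

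\medskip
Define
\[
Z^\circ=\int_{E\setminus S}e^{-\gamma U^\circ}dm,\qquad\mu^\circ=\frac{\1_{E\setminus S}\,e^{-\gamma U^\circ}}{Z^\circ}\,m,\qquad w=\frac{e^{-(\gamma-\gamma_c)U(x)}}{Z^\circ}.
\]
If $Z^\circ=0$, we let $\mu^\circ=\delta_x$ and $w=0$. In both regimes these three objects are $\mathcal A$-measurable.

\begin{Lemma}\label{replace}
There is an event $\mathcal N$ with the following properties. The measure $\Q(\mathcal H\cap\mathcal N)$ is negligible. Outside $\mathcal N$, if $\max(Z,Z^\circ)^\alpha\ge t^{-2}$, then
\[
|Z/Z^\circ-1|\le C/t\qquad\text{and}\qquad\|\mu-\mu^\circ\|_{TV}\le C/t .
\]
\end{Lemma}

\noindent{\it Proof.} Let $y\notin S$. If $D(x,y)<L$, then A1 gives $\int_JQ_r(x,y)^2dr\le Ce^{-2c_0L}$. If $D(x,y)>t-L$, which occurs only for $\gamma>\gamma_c$, the same bound holds for $Q_r-1$. In that case $\int_Jd\beta_r=0$. So in both cases $\Var\,\Delta(y)\le Ce^{-2c_0L}$.

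Set
\[
W=\int_{E\setminus S}\big(e^{-\gamma U}+e^{-\gamma U^\circ}\big)\1_{\{|\Delta|>1/t\}}\,dm .
\]
All the Gaussian variables involved have mean and variance $O(t)$, and $m(E)\le e^{Ct}$. The Cauchy--Schwarz inequality therefore gives
\[
\int W\,d\Q\le e^{Ct}\exp\big(-c\,t^{-2}e^{2c_0L}\big)\le e^{-t}.
\]
Let $\mathcal N=\{Z_S+W>e^{-\ell^{3/2}}\}$. By Proposition \ref{shell} and Markov's inequality, $\Q(\mathcal H\cap\mathcal N)$ is negligible. Outside $\mathcal N$,
\[
\int_E\big|e^{-\gamma U}-\1_{E\setminus S}\,e^{-\gamma U^\circ}\big|\,dm\le\frac Ct Z^\circ+Z_S+W\le\frac CtZ^\circ+e^{-\ell^{3/2}}.
\]
If $Z$ or $Z^\circ$ is at least $t^{-2/\alpha}$, it follows that $Z^\circ\ge\frac12t^{-2/\alpha}$. The right-hand side is then at most $CZ^\circ/t$, which gives both claims.\qed

\subsection{Comparison in total variation}

Let $\mathcal V\in\mathcal A$ be the event on which $(Z^\circ)^\alpha\ge t^{-2}$, $w\le t^2$, and $|B_s|\le\ell^4\sqrt L$ for all $s\le2L$. If $\gamma>\gamma_c$, we require the last bound also for $s\ge t-2L$. Define
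\[
\nu=w\,\1_{\mathcal V\cap\mathcal H}\,\Q,\qquad\mathcal K=(\mathcal V\cap\mathcal H)\setminus\mathcal N .
\]

\begin{Lemma}\label{TV}
We have $\bP(\mathcal K^c)\le Ct^{-c}$ and $\|\bP-\nu\|_{TV}\le Ct^{-c}$.
\end{Lemma}

\noindent{\it Proof.} On $(\mathcal T'\cap\mathcal H)\setminus\mathcal N$, Lemma \ref{replace} gives $Z^\circ=(1+O(1/t))Z$. Hence $w=(1+O(1/t))\,d\bP/d\Q$ there. Since $\kappa+2\epsilon<2$, the first two conditions of $\mathcal V$ hold. The conditions on the path follow from (b), (c) and (d). So this event is contained in $\mathcal K$.

By Proposition \ref{repulsion}, $\bP(\mathcal T'\cap\mathcal H\cap\mathcal N)\le t^2\Q(\mathcal H\cap\mathcal N)$, which is negligible. The same proposition then gives $\bP(\mathcal K^c)\le Ct^{-c}$.

Next, $\nu(\mathcal K^c)\le t^2\Q(\mathcal H\cap\mathcal N)$ is negligible. On $\mathcal K$ we have $d\nu/d\bP=Z/Z^\circ=1+O(1/t)$. This proves the second claim.\qed

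\subsection{End of the proof}

The event $\mathcal H$ is the intersection of an event of $\mathcal A$ with $\{\min_JB\ge\ell^2\}$. The other factors in $d\nu/d\Q$ are $\mathcal A$-measurable. By $(*)$, under $\nu$ and given $\mathcal A$, the process $\eta_s=B_{2L+s}-\ell^2$, $s\le T$, is a Brownian bridge or a Brownian motion conditioned to stay positive. Its prescribed endpoints are at most $\ell^4\sqrt L$.

Define a $1$-Lipschitz map $\Theta$ on $C([0,1])$ by
\[
(\Theta u)_a=\sqrt{T/t}\;u_{\tau(a)},\qquad\tau(a)=0\vee\frac{at-2L}T\wedge1 .
\]
On $\mathcal V$, the path $\widehat B$ is within $C\ell^4t^{-1/4}$ of $\Theta(T^{-1/2}\eta_{T\cdot})$. Also $|\tau(a)-a|\le Ct^{-1/2}$, so Lemma \ref{conditioned} gives $\E\|\Theta\e-\e\|_\infty\le Ct^{-1/5}$. Applying the same lemma to $f\circ\Theta$, we find
\begin{equation}\label{condlaw}
\big|\nu[f(\widehat B)\mid\mathcal A]-\E f(\e)\big|\le Ct^{-1/5},\qquad f\in\mathcal L .
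\end{equation}

Let $Y=\int F(x,\cdot)\,d\mu^{\otimes(n-1)}$, and define $Y^\circ$ in the same way with $\mu^\circ$. Then $Y^\circ$ is $\mathcal A$-measurable, and $|Y-Y^\circ|\le C/t$ on $\mathcal K$. By Lemma \ref{TV} and \eqref{condlaw},
\begin{align*}
\E\langle F\,f(\widehat B(x_1))\rangle=\bE[Yf(\widehat B)]&=\int Y^\circ f(\widehat B)\,d\nu+O(t^{-c})\\
&=\E f(\e)\int Y^\circ d\nu+O(t^{-c}).
\end{align*}
The case $f=1$ shows that $\int Y^\circ d\nu=\E\langle F\rangle+O(t^{-c})$. The theorem follows.\qed

\section{Proofs for the four models}\label{sec:models}

We now prove Proposition \ref{examples}.

\subsection{Covariances and volumes}

{\bf Star scale invariant fields.} We have $Q_r(x,y)=k(e^r(x-y))$. For $r\le D(x,y)$ this is $1+O(e^{r-D(x,y)})$, and it vanishes for $r>D(x,y)+C$. Integrating in $r$ gives the covariance bounds of A1. For A2, take cubes of side $1/\lceil e^s\rceil$.

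\medskip\noindent{\bf Trees.} For the polymer, realize each edge weight as the increment of an independent Brownian motion over a time $\ln b$, and concatenate these motions along each branch. For branching Brownian motion, $X_s(x)$ is the position at time $s$ of the ancestor of $x$. In both cases $Q_r(x,y)=\1_{\{r\le D(x,y)\}}$, so A1 holds. The cells of level $s$ are the sets of descendants of a common ancestor at time $s$.

Condition A2 is immediate for the polymer. For branching Brownian motion, the population at time $s$ is geometric with mean $e^s$. It thus exceeds $ue^s$ with probability at most $e^{1-u}$. By union bounds, the following holds outside a negligible event. The final population is at most $\ell^2e^t$. At each integer time $s\le t$ there are at most $te^s$ particles, and each has at most $t^2e^{t-s}$ descendants at time $t$. Rounding $s$ gives A2.

\medskip\noindent{\bf Discrete free field.} Condition A2 is immediate, with squares as cells and single sites at level $t$. For A1 we use the concentric decomposition of \cite{BL} and standard estimates on Green functions and discrete harmonic functions \cite{LL}.

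Let $p$ be the largest integer with $2^p\le\delta N/2$. For $x\in E$, put $\Lambda_0=V_N$, $\Lambda_{p+2}=\emptyset$, and
\[
\Lambda_j=\{y:|y-x|_\infty<2^{p+1-j}\},\qquad1\le j\le p+1 .
\]
Let $M_j(x)$ be the conditional expectation of $H(x)$ given the field outside $\Lambda_j$. This is a Gaussian martingale from $0$ to $H(x)$, with variances $v_j=j\ln2+O(1)$. Insert independent Brownian bridges to obtain a Brownian motion with $X_{v_j}(x)=M_j(x)$.

Let $G_\Lambda$ be the covariance of the free field in $\Lambda$. By the Markov property of the field,
\[
\Cov(M_{j+1}(x)-M_j(x),H(y))=G_{\Lambda_j}(x,y)-G_{\Lambda_{j+1}}(x,y)=:\psi_j(y).
\]
Hence $Q_r(x,y)=\psi_j(y)/\psi_j(x)$ for $v_j<r<v_{j+1}$. We have $0\le\psi_j\le C$ and $\psi_j(x)\ge c$. The function $\psi_j$ vanishes outside $\Lambda_j$ and is harmonic in $\Lambda_{j+1}$. The gradient estimate for harmonic functions gives $|\psi_j(y)-\psi_j(x)|\le C2^j|x-y|/N$. These facts imply the required bound on $Q$.

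Finally, for $1\le j\le p+1$, $M_j(x)$ is an average of $H$ over sites within distance $CN2^{-j}$ of $x$. Therefore $\Cov(M_j(x),M_j(y))\ge(j\ln2)\wedge D(x,y)-C$. Choosing $j$ with $|v_j-s|\le C$ gives the bound on $\Var(X_s(x)-X_s(y))$.

\subsection{Lower tail of the partition function}

We prove A3. It is enough to consider large $y$. We take $r=c_1y+O(1)$, with $c_1>0$ small, such that $t-r$ is an integer. Note that $r=O(\ell^2)$.

\medskip\noindent{\bf The first three models.} Identify lattice sites with small squares and leaves with $b$-adic intervals. Then $H$ is a field on $[0,1]^d$, the measure $m$ is comparable to $e^{dt}dx$, and
\[
\Var\,H(x)=t+O(1),\qquad\Cov(H(x),H(x'))\le t\wedge\ln_+\frac1{|x-x'|}+C .
\]
With $\lambda=(\gamma-\gamma_c)^2/2$, it follows that
\[
Z\ge c\,e^{\lambda t}\widehat Z,\qquad\widehat Z=\int_{[0,1]^d}e^{\gamma H(x)-\frac{\gamma^2}2\Var H(x)}dx .
\]

Let $X^\star$ be a star scale invariant field whose kernel $k$ is smooth, radial and supported in the unit ball. The covariance of $H$ is at most $r+C+K_{t-r}(e^r(x-x'))$. This is the covariance of $\Omega+X^\star_{t-r}(e^rx)$, where $\Omega$ is an independent centered Gaussian variable of variance $r+C$. Let $\widehat Z'$ be the analogue of $\widehat Z$ for this field. Kahane's inequality (Theorem \ref{kahane}) gives
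\[
\P(\widehat Z\le1/\theta)\le e\,\E e^{-\theta\widehat Z}\le e\,\E e^{-\theta\widehat Z'},\qquad\theta>0 .
\]

As in \cite{MRV}, place at least $ce^{dr}$ unit cubes in $[0,e^r]^d$, at mutual distance at least $1$. Their masses $M^{(i)}$ under $e^{\gamma X^\star_{t-r}-\gamma^2(t-r)/2}dx$ are independent and identically distributed, and
\[
\widehat Z'\ge e^{\gamma\Omega-\gamma^2(r+C)/2-dr}\max_iM^{(i)} .
\]
By Theorem \ref{freezing}, each $M^{(i)}$ exceeds $c\,e^{-\lambda t}t^{-\kappa/\alpha}$ with probability at least $1/2$. Also $\P(\Omega<-r)\le Ce^{-r/4}$. Hence $\widehat Z'\ge c\,e^{-Cr}e^{-\lambda t}t^{-\kappa/\alpha}$ with probability at least $1-Ce^{-r/4}$.

Now choose $\theta$ to be a small constant times $e^{\lambda t}t^{\kappa/\alpha}e^{y/\alpha}$. We obtain
\[
\P(Z^\alpha\le t^{-\kappa}e^{-y})\le Ce^{-r/4}+C\exp\big(-c\,e^{y/\alpha-Cr}\big).
\]
For $c_1$ small enough this is A3.

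\medskip\noindent{\bf Branching Brownian motion.} Write $Z_t$ for $Z$. By Theorem \ref{BBM}, $\P(Z_j^\alpha\ge cj^{-\kappa})\ge1/2$ for large integers $j$. If $\gamma>\gamma_c$, this uses only the contribution of the highest particle.

With probability at least $1-2e^{-r/2}$, there are at least $e^{r/2}$ particles at time $r$, all of them above $-2r$. On this event, $Z_t$ is at least $e^{-\gamma(2+\gamma_c)r}$ times the maximum of $\lceil e^{r/2}\rceil$ independent copies of $Z_{t-r}$. Hence $\P(Z_t^\alpha\le c\,e^{-Cr}t^{-\kappa})\le Ce^{-r/2}$, which gives A3 for $c_1$ small.\qed

\appendix
\section{Toolbox}

\subsection{Results from the literature}

\begin{theorem}[\cite{MRV} for $\gamma>\gamma_c$; \cite{DRSV1,DRSV2} for $\gamma=\gamma_c$]\label{freezing}
Let $X^\star$ be a star scale invariant field as in Section \ref{models}, with a smooth radial kernel. Then
\[
t^{\kappa\gamma/\gamma_c}\,e^{t(\gamma-\gamma_c)^2/2}\int_{[0,1]^d}e^{\gamma X^\star_t(x)-\gamma^2t/2}\,dx
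\]
converges in law, as $t\to\infty$, to an almost surely positive and finite random variable.
\end{theorem}

\begin{theorem}[\cite{Kah}]\label{kahane}
Let $H,H'$ be centered, piecewise continuous Gaussian fields on $[0,1]^d$, with $\Cov(H(x),H(y))\le\Cov(H'(x),H'(y))$ for all $x,y$. For $\theta>0$,
\[
\E\exp\Big(-\theta\int e^{H-\frac12\Var H}dx\Big)\le\E\exp\Big(-\theta\int e^{H'-\frac12\Var H'}dx\Big).
\]
\end{theorem}

\begin{theorem}[\cite{Bra,AS}]\label{BBM}
For branching Brownian motion, $\max_xH(x)-\sqrt2\,t+\frac3{2\sqrt2}\ln t$ is tight. Along integer times, $\sqrt t\sum_xe^{\sqrt2H(x)-2t}$ converges in probability to an almost surely positive limit.
\end{theorem}

\subsection{Brownian estimates}

By the reflection principle, the density of Brownian motion killed at $0$ satisfies
\begin{equation}\label{killed}
p_s(z,z')\le\frac{zz'}{s^{3/2}},\qquad\int_0^\infty p_s(z,z')\,dz'\le1\wedge\frac z{\sqrt s}.
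\end{equation}
Below, $\mathbf W$ is a three dimensional Brownian motion from $0$, and $\mathbf W^{br}$ is its bridge on $[0,1]$. The excursion has the law of $|\mathbf W^{br}|$. The meander has the law of $|\mathbf W|$ under the Wiener measure weighted by a constant times $|\mathbf W_1|^{-1}$. See \cite{Imh,RY}.

\begin{Lemma}\label{conditioned}
Let $0<z,z'\le\rho$. Let $\eta$ be a Brownian bridge from $z$ to $z'$ if $\e$ is the excursion, and a Brownian motion from $z$ if $\e$ is the meander. Condition $\eta$ to stay positive on its time interval $[0,T]$. Then
\[
|\E f(T^{-1/2}\eta_{T\cdot})-\E f(\e)|\le C\rho/\sqrt T,\qquad f\in\mathcal L .
\]
Moreover $\E\sup_{|a-a'|\le u}|\e_a-\e_{a'}|\le Cu^{2/5}$ for $u\le1$.
\end{Lemma}

\noindent{\it Proof.} By scaling we may take $T=1$. The conditioned bridge is a three dimensional Bessel bridge. It is thus the norm of $\mathbf W^{br}$ plus an independent affine function whose endpoints have norms $z$ and $z'$. So it is within $\rho$ of $|\mathbf W^{br}|$.

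The conditioned motion has the law of $|\mathbf z+\mathbf W|$, with $|\mathbf z|=z$, under the normalized weight $|\mathbf z+\mathbf W_1|^{-1}$. This path is within $\rho$ of $|\mathbf W|$. In dimension three $\E|\mathbf z+\mathbf W_1|^{-2}\le C$, so
\[
\E\big||\mathbf z+\mathbf W_1|^{-1}-|\mathbf W_1|^{-1}\big|\le z\,\E\big[|\mathbf z+\mathbf W_1|^{-1}|\mathbf W_1|^{-1}\big]\le C\rho .
\]
This proves the first claim. The second follows from the H\"older continuity of $\mathbf W$ and, for the meander, from the Cauchy--Schwarz inequality.\qed

\begin{Lemma}\label{means}
The function $\varphi(a)=\E\,\e_a$ is given by
\[
\varphi(a)=\sqrt{\tfrac8\pi\,a(1-a)}\quad\text{(excursion)},\qquad\varphi(a)=\sqrt{\tfrac2\pi}\,\Big(\sqrt{a(1-a)}+\arcsin\sqrt a\Big)\quad\text{(meander)}.
\]
In particular \eqref{alphaphi} holds.
\end{Lemma}

\noindent{\it Proof.} The first formula follows from $\E|\mathbf W_1|=\sqrt{8/\pi}$. Let $\Omega$ be a standard Gaussian variable. The meander at time $a$ has density $a^{-3/2}z\,e^{-z^2/2a}\,\P(\sqrt{1-a}\,|\Omega|\le z)$. With $u=\sqrt{a/(1-a)}$, its mean is
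\[
\int_0^\infty z^2e^{-z^2/2}\,\P(|\Omega|\le uz)\,dz .
\]
This vanishes at $u=0$ and has derivative $2\sqrt{2/\pi}\,(1+u^2)^{-2}$ in $u$. It therefore equals $\sqrt{2/\pi}\,\big(\arctan u+\frac u{1+u^2}\big)$, which is the second formula.

Differentiating in $a$ gives $\varphi'(a)=\sqrt{2/\pi}\,(1-2a)/\sqrt{a(1-a)}$ for the excursion and $\varphi'(a)=\sqrt{2/\pi}\sqrt{(1-a)/a}$ for the meander. This agrees with \eqref{alphat}.\qed

\end{document}
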